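\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\fp}{f^{+}}
\newcommand{\fm}{f^{-}}
\newcommand{\hc}{\hat c}

\begin{document}

\title{Optimal Approximation for Ranking Tournaments\\under Precedence Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the approximability of minimum feedback arc set in tournaments when the output ranking must extend a given partial order.
\begin{itemize}
\item For tournaments whose weights obey probability constraints, we give a deterministic $(2+\varepsilon)$-approximation. It applies two different rounding functions to an LP solution, as Chawla, Makarychev, Schramm and Yaroslavtsev did for correlation clustering.
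\item Under the Small Set Expansion Hypothesis, a factor of $2-\varepsilon$ is NP-hard to achieve, even when the tournament is a single total order.
\item To prove the lower bound, we derive the $k$-partite hypothesis of Bazzi and Norouzi-Fard (ESA'15) from the Small Set Expansion Hypothesis. By their reductions, the latter hypothesis therefore rules out every constant factor for precedence-constrained makespan on related machines.
\end{itemize}
The best previous factor for the ranking problem was $3$, due to van Zuylen, Hegde, Jain and Williamson (SODA'07). Our lower bound also shows that their factor of $2$ for constrained rank aggregation is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper is about \emph{constrained ranking}. We are given the outcome of a comparison between every two of $n$ objects, together with a partial order on the objects. We want to list the objects in an order that extends the partial order and contradicts as few comparisons as possible. The comparisons can conflict with each other: $u$ may beat $v$, which beats $w$, which beats $u$. They can also conflict with the partial order, and then the partial order prevails.

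With an empty partial order, this is the feedback arc set problem in tournaments. Its weighted form includes Kemeny rank aggregation, where the weight of a comparison is the fraction of voters who support it. Precedence constraints express requirements that the data may not overrule, such as prerequisites among tasks. They make the problem NP-hard even for a single voter, where the goal is to find a topological order with the fewest inversions~\cite{BGH13}.

The unconstrained problem is well understood. Ailon, Charikar and Newman~\cite{ACN08} obtained a factor of $2.5$ by LP rounding, and Kenyon-Mathieu and Schudy~\cite{KS07} found a polynomial-time approximation scheme (PTAS). Neither algorithm respects precedence constraints. For the constrained problem, van Zuylen, Hegde, Jain and Williamson~\cite{ZHJW07,ZW09} gave a $3$-approximation, and a $2$-approximation for weights that satisfy the triangle inequality, as they do in rank aggregation. To our knowledge, neither factor has since been improved or shown to be optimal.

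\subsection{Our Results}
An instance of Constrained Ranking consists of a set $V$ of $n$ vertices, a strict partial order $\prec$ on $V$, and rational costs $c_{uv}\ge 0$ for $u\ne v$. The costs obey the \emph{probability constraints} $c_{uv}+c_{vu}=1$. A ranking of $V$ pays $c_{uv}$ whenever it places $u$ before $v$. It is \emph{feasible} if it extends $\prec$, and $\OPT$ is the least cost of a feasible ranking. Unweighted tournaments are the case $c_{uv}\in\{0,1\}$.

We show that the right factor for this problem is $2$.

\begin{theorem}\label{thm:main}
For every fixed $\varepsilon>0$, Constrained Ranking has a deterministic polynomial-time $(2+\varepsilon)$-approximation algorithm.
\end{theorem}

The matching lower bound is conditional. It assumes the Small Set Expansion Hypothesis (SSEH) of Raghavendra and Steurer~\cite{RS10}, which we recall in Section~\ref{sec:layers}.

\begin{theorem}\label{thm:hard}
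Assume SSEH. For every $\varepsilon>0$, it is NP-hard to approximate Constrained Ranking within $2-\varepsilon$, even on unweighted transitive tournaments.
\end{theorem}

\begin{table}[t]
\centering
\begin{tabular}{|l||c|c|c|}
\hline
& \textsc{Previous Factor} & \textsc{Our Factor} & \textsc{Our Lower Bound}\\
\hline
Probability constraints & 3~\cite{ZHJW07} & $2+\varepsilon$, Thm~\ref{thm:main} & $2-\varepsilon$, Thm~\ref{thm:hard}\\
\hline
Rank aggregation & 2~\cite{ZHJW07} & --- & $2-\varepsilon$, Thm~\ref{thm:hard}\\
\hline
Single voter & 2~\cite{ZHJW07,BGH13} & --- & $2-\varepsilon$, Thm~\ref{thm:hard}\\
\hline
Gap of the standard LP & 3~\cite{ZHJW07} & $8/3$, Thm~\ref{thm:pivot} & $2-\varepsilon$, Thm~\ref{thm:gap}\\
\hline
\end{tabular}
\caption{Ranking under precedence constraints. The first three lower bounds assume SSEH.}
\label{table:results}
\end{table}

Theorem~\ref{thm:hard} follows from a statement about layered graphs. A \emph{$k$-layered graph} has disjoint vertex sets $V_1,\dots,V_k$ of a common size $N$, and each edge goes from some $V_\ell$ to $V_{\ell+1}$. We call the graph
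\begin{itemize}
\item \emph{$(Q,\delta)$-sliceable} if there is a map $h$ from the vertices to $\{1,\dots,Q\}$ such that $h(u)\le h(v)$ for every edge $(u,v)$, and $h$ takes each value at least $(1-\delta)N/Q$ times in each layer;
\item \emph{$\delta$-connected} if, for every $\ell<k$, any two sets $S\subseteq V_\ell$ and $T\subseteq V_{\ell+1}$ of size at least $\delta N$ are joined by an edge.
\end{itemize}

\begin{theorem}\label{thm:layers}
Assume SSEH. For all integers $k,Q\ge2$ and all $\delta\in(0,1/2]$, it is NP-hard to distinguish $(Q,\delta)$-sliceable $k$-layered graphs from $\delta$-connected ones.
\end{theorem}

Bansal and Khot~\cite{BK09} proved the case $k=2$ under a strengthened Unique Games Conjecture. Bazzi and Norouzi-Fard~\cite{BN15} proposed the statement for general $k$ as a new hypothesis. We reduce the general case to the case $k=Q=2$, so Theorems~\ref{thm:hard} and~\ref{thm:layers} also hold under the conjecture of Bansal and Khot. Bazzi and Norouzi-Fard proved that their hypothesis implies the two conclusions below.

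\begin{corollary}[Theorem~\ref{thm:layers} and \cite{BN15}]
Assume SSEH. Minimum makespan with precedence constraints is NP-hard to approximate within any constant on related machines ($Q|\mathit{prec}|C_{\max}$). It is NP-hard to approximate within $2-\varepsilon$ on identical machines with preemption ($P|\mathit{prec},\mathit{pmtn}|C_{\max}$).
\end{corollary}

Whether the first of these problems has a constant-factor approximation is among the ten open problems of Schuurman and Woeginger~\cite{SW99}.

The algorithm of Theorem~\ref{thm:main} makes $O(n^4/\varepsilon^2)$ calls to a PTAS. We also give a much simpler pivot algorithm, which solves one LP and achieves a factor of $8/3$. Table~\ref{table:results} collects the bounds.

\subsection{Our Methodology}
Our rounding resembles that of Chawla, Makarychev, Schramm and Yaroslavtsev~\cite{CMSY15}. To round the correlation clustering LP, they pass each LP value through a function: a nonlinear $\fp$ on positive edges and a different function $\fm$ on negative edges. The analysis reduces to local inequalities, and these in turn show where the functions must lie. A nonlinear rounding function had appeared earlier in Ailon's work on aggregating partial rankings~\cite{Ailon10}.

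In~\cite{CMSY15}, the transformed values are probabilities for a pivot step. We cannot use them in this way. If $u\prec v$ and the two vertices compare differently with the pivot, they would be rounded by different functions and could land in the wrong order. We use the transformed values as \emph{prices} instead. Placing $u$ before $v$ is priced by $\fp$ if this agrees with the input, and by $\fm$ if it does not. We then find a cheap ranking for these prices, ignoring $\prec$.

We design the functions so that each price depends on the input comparison, while the \emph{difference} between the two prices of a pair depends only on the LP value. An inequality on triples then lets us repair every violated precedence constraint for free. In this scheme the two functions must differ, and an affine $\fp$ cannot improve on the factor $3$.

For the lower bound, each layer consists of long strings over the vertices of a hard bipartite graph. From one layer to the next, a constant fraction of the coordinates cross from the left side to the right, and a bounded number of coordinates may change arbitrarily. A hidden bisection of the bipartite graph gives the strings a score that is distributed almost identically in all layers. If the bipartite graph expands, a variance inequality in the spirit of Margulis's sharp threshold theorem~\cite{Mar74} shows that no such score exists.

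\subsection{Other Related Work}
Van Zuylen and Williamson~\cite{ZW09} showed that if all voters obey the partial order, any output ranking can be made feasible at no cost. Our repair step is an exchange argument of the same kind; the rounding functions make it available for arbitrary inputs. Using a failed rounding attempt to improve the fractional solution is the round-or-cut method~\cite{CFLP00}, which we implement with the relaxation method of Agmon~\cite{Agm54}.

The paper~\cite{ZHJW07} also gave a $3$-approximation for correlation clustering with must-link and cannot-link constraints. Following work of Azizeddin, Kipouridis and Varma~\cite{AKV26}, Cao and Xu~\cite{CX26} recently obtained the optimal factor for that problem. Precedence-constrained scheduling to minimize weighted completion time is another constrained ordering problem with conditional hardness $2-\varepsilon$~\cite{BK09}. Its pair costs do not obey probability constraints. In a tournament the pairs inside a layer also cost something, which is why we need many layers.

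\subsection{Organization}
Section~\ref{sec:alg} proves Theorem~\ref{thm:main}, and Section~\ref{sec:choose} explains the choice of rounding functions. Section~\ref{sec:lower} contains the integrality gap and the proofs of Theorems~\ref{thm:hard} and~\ref{thm:layers}. Section~\ref{sec:pivot} analyzes the pivot algorithm.

\section{Approximation Algorithm}\label{sec:alg}
All vectors in this section are indexed by ordered pairs of distinct vertices. We identify a ranking $\pi$ with the vector in which $\pi_{uv}=1$ if $u$ comes before $v$, and $\pi_{uv}=0$ otherwise. Its cost is then $c\cdot\pi$. The standard LP relaxation minimizes $c\cdot x$ over the polytope $P$ given by
\begin{align}
x_{uv}+x_{vu}&=1,\quad x_{uv}\ge0 &&\text{for all }u\ne v,\notag\\
x_{uw}&\le x_{uv}+x_{vw} &&\text{for all distinct }u,v,w,\label{eq:tri}\\
x_{uv}&=1 &&\text{for all }u\prec v.\notag
\end{align}
Every feasible ranking lies in $P$. If $u\prec v$, then $x_{vu}=0$, and~(\ref{eq:tri}) gives
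\begin{equation}\label{eq:dom}
x_{vw}\le x_{uw}\qquad\text{for all }w\notin\{u,v\}.
\end{equation}

We use the following result as a black box.

\begin{theorem}[Kenyon-Mathieu and Schudy~\cite{KS07}]\label{thm:ptas}
Fix $b\in(0,1]$ and $\gamma>0$. Given nonnegative rationals $a_{uv}$ with $b\le a_{uv}+a_{vu}\le1$, one can find in deterministic polynomial time a ranking $\pi$ with $a\cdot\pi\le(1+\gamma)\,a\cdot\sigma$ for every ranking $\sigma$.
\end{theorem}

The rounding procedure is as follows.

\medskip\hrule\medskip
\noindent\textbf{Procedure} \textsc{Round}

\noindent\textbf{Input:} An instance $(V,\prec,c)$ and a point $x\in P$.

\noindent\textbf{Output:} A feasible ranking.
\begin{itemize}
\item For all $u\ne v$, compute the price
\begin{equation}\label{eq:price}
\hc_{uv}=(1-c_{uv})\,\fp(x_{uv})+c_{uv}\,\fm(x_{uv}).
\end{equation}
\item Ignoring $\prec$, use Theorem~\ref{thm:ptas} to find a ranking $\pi$ that minimizes $\hc\cdot\pi$ within a factor $1+\gamma$.
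\item While there is a pair $u\prec v$ with $v$ before $u$ in $\pi$, exchange the positions of $u$ and $v$.
\item Output $\pi$.
\end{itemize}
\hrule\medskip

\begin{theorem}\label{thm:round}
Fix $\gamma>0$, and let
\[
\fp(x)=\begin{cases}2,&\text{if }x\le 1/4,\\ 3-4x,&\text{if }1/4\le x\le 3/4,\\ 0,&\text{if }x\ge3/4,\end{cases}
\qquad\qquad \fm(x)=1.
\]
For every rational $x\in P$, \textsc{Round} runs in polynomial time and returns a feasible ranking $\pi$. Moreover,
\[
c\cdot\pi\le(1+\gamma)\,\hc\cdot\sigma\ \text{ for every ranking }\sigma,
\qquad\text{and}\qquad
\hc\cdot x\le 2\,c\cdot x .
\]
\end{theorem}

If $x$ is a convex combination of rankings, the two inequalities give $c\cdot\pi\le2(1+\gamma)\,c\cdot x$. Not every point of $P$ has this form, and Section~\ref{sec:search} shows how to find a point on which \textsc{Round} does well. If we want to round an arbitrary point of $P$, we have the following guarantee.

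\begin{theorem}[See Section~\ref{sec:pivot}]\label{thm:pivot}
Given $x\in P$, a deterministic polynomial-time pivot algorithm finds a feasible ranking of cost at most $\frac83\,c\cdot x$.
\end{theorem}

\subsection{Analysis}
We call a pair $(\fp,\fm)$ \emph{$\alpha$-admissible} if the following hold on $[0,1]$.
\begin{enumerate}
\item[(C1)] $\fp(x)\ge0$ and $\fm(x)\ge1$.
\item[(C2)] $x\fm(x)+(1-x)\fp(1-x)\le\alpha x$.
\item[(C3)] The functions $\fm(1-x)-\fp(x)$ and $\fp(1-x)-\fm(x)$ coincide, and their common value $\varphi(x)$ is nondecreasing.
\end{enumerate}
Condition (C3) implies $\varphi(1-x)=-\varphi(x)$. Hence $\varphi(1/2)=0$ and $\varphi(1)\ge0$.

\begin{lemma}\label{lem:prices}
Let $(\fp,\fm)$ be $\alpha$-admissible and let $x\in P$. The prices~(\ref{eq:price}) satisfy
\[
\text{(a) }\ \hc_{uv}\ge c_{uv},\qquad
\text{(b) }\ \hc\cdot x\le\alpha\,c\cdot x,\qquad
\text{(c) }\ \hc_{vu}-\hc_{uv}=\varphi(x_{uv}).
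\]
\end{lemma}
\begin{proof}
Part (a) is immediate from (C1). Fix a pair, and write $a=c_{uv}$ and $y=x_{uv}$. Then
\[
\hc_{uv}=(1-a)\fp(y)+a\fm(y),\qquad \hc_{vu}=a\fp(1-y)+(1-a)\fm(1-y).
\]
Subtracting and applying (C3) gives (c). Applying (C2) at $y$ and at $1-y$ gives
\begin{align*}
y\,\hc_{uv}+(1-y)\,\hc_{vu}
&=a\bigl[y\fm(y)+(1-y)\fp(1-y)\bigr]+(1-a)\bigl[(1-y)\fm(1-y)+y\fp(y)\bigr]\\
&\le\alpha\bigl(ay+(1-a)(1-y)\bigr)=\alpha\,(c_{uv}x_{uv}+c_{vu}x_{vu}).
\end{align*}
Summing over unordered pairs gives (b).
\end{proof}

\begin{claim}\label{clm:adm}
The functions of Theorem~\ref{thm:round} are $2$-admissible.
\end{claim}
\begin{proof}
Condition (C1) is clear. We have $\fp(x)+\fp(1-x)=2$, so (C3) holds with $\varphi=1-\fp$. Condition (C2) asks for $(1-x)\fp(1-x)\le x$. This holds because $\fp(1-x)\le\max(0,4x-1)$ and
\[
x-(1-x)(4x-1)=(2x-1)^2\ge0.\qedhere
\]
\end{proof}

\subsection{Triple-Based Analysis}
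We now show that the repair loop costs nothing.

\begin{lemma}\label{lem:swap}
For admissible functions, no exchange made by \textsc{Round} increases $\hc\cdot\pi$, and there are at most $n^3$ exchanges.
\end{lemma}
\begin{proof}
Suppose $u\prec v$ and $v$ comes before $u$. The exchange reverses the pair $\{u,v\}$, which changes the price by $\hc_{uv}-\hc_{vu}=-\varphi(1)\le0$. The only other pairs affected are $\{u,w\}$ and $\{v,w\}$, for $w$ lying between $v$ and $u$. Such a triple goes from the order $v,w,u$ to the order $u,w,v$. By Lemma~\ref{lem:prices}(c), the price of these two pairs changes by
\[
(\hc_{uw}-\hc_{wu})+(\hc_{wv}-\hc_{vw})=\varphi(x_{vw})-\varphi(x_{uw}).
\]
This is at most $0$, by~(\ref{eq:dom}) and the monotonicity of $\varphi$.

To count exchanges, let $i(w)$ be the position of $w$ in some fixed feasible ranking, and let $j(w)$ be its current position. An exchange increases $\sum_w i(w)j(w)$ by $(i(v)-i(u))(j(u)-j(v))\ge1$. The sum always lies between $0$ and $n^3$.
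\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
For our functions,
\[
\hc_{uv}+\hc_{vu}=1+c_{vu}\fp(x_{uv})+c_{uv}\fp(x_{vu})\in[1,3].
\]
So Theorem~\ref{thm:ptas} applies to $\hc/3$ with $b=1/3$. By Claim~\ref{clm:adm} and Lemma~\ref{lem:swap}, the loop ends in polynomial time with a feasible $\pi$ that satisfies $\hc\cdot\pi\le(1+\gamma)\,\hc\cdot\sigma$ for all rankings $\sigma$. Parts (a) and (b) of Lemma~\ref{lem:prices} now give the two inequalities.
\end{proof}

\subsection{Finding the LP Solution}\label{sec:search}
Whenever \textsc{Round} returns a poor ranking, a small step along $\hc-2c$ brings $x$ closer to the optimal ranking.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\varepsilon\le1$ is rational. First test whether the relation $\{(u,v):c_{uv}<1/2\}$ is a feasible ranking. If so, every pair pays the smaller of its two costs, and we output this ranking. Otherwise every feasible ranking pays at least $1/2$ on some pair, so $\OPT\ge1/2$. Set
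\[
\gamma=\frac\varepsilon4,\qquad \kappa=\frac\varepsilon8,\qquad \lambda=\frac{\kappa}{4n^2},\qquad \rho=\frac{\lambda\kappa}{10n^2},\qquad T=\Bigl\lceil\frac{2n^2}{\lambda\kappa}\Bigr\rceil .
\]
Let $x^0\in P$ be any feasible ranking. For $t=0,\dots,T-1$, do the following.
\begin{itemize}
\item Run \textsc{Round} on $x^t$, obtaining prices $\hc^{\,t}$ and a ranking $\pi^t$. Let $g^t=\hc^{\,t}-2c$.
\item Obtain $y^t$ by rounding each coordinate of $x^t+\lambda g^t$ down to a multiple of $\rho$.
\item Let $x^{t+1}$ be the point of $P$ nearest to $y^t$ in Euclidean distance.
\end{itemize}
Output the cheapest $\pi^t$. The projection is a convex quadratic program, which can be solved exactly in polynomial time~\cite{KTK80}. The bit length of $y^t$ is polynomially bounded independently of $t$, so the whole algorithm runs in polynomial time.

Let $\sigma$ be an optimal feasible ranking. Suppose, for a contradiction, that $c\cdot\pi^t>(2+\varepsilon)\OPT$ for every $t$. Theorem~\ref{thm:round} gives $g^t\cdot x^t\le0$ and
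\[
g^t\cdot\sigma\ \ge\ \Bigl(\frac{2+4\gamma}{1+\gamma}-2\Bigr)\OPT\ \ge\ \gamma\,\OPT\ \ge\ \kappa .
\]
The coordinates of $\hc^{\,t}$ and $2c$ lie in $[0,2]$, so $\|g^t\|^2\le4n^2$. Therefore
\[
\|x^t+\lambda g^t-\sigma\|^2\le\|x^t-\sigma\|^2-2\lambda\kappa+4\lambda^2n^2=\|x^t-\sigma\|^2-\lambda\kappa .
\]
The coordinates of $x^t+\lambda g^t-\sigma$ lie in $[-2,2]$. Rounding thus adds at most $5\rho n^2=\lambda\kappa/2$ to the squared distance from $\sigma$. Projecting onto the convex set $P$ does not increase the distance from $\sigma\in P$. Hence each iteration lowers $\|x^t-\sigma\|^2$ by at least $\lambda\kappa/2$. Since $\|x^0-\sigma\|^2<n^2$, we get $\|x^T-\sigma\|^2<0$, which is absurd.
\end{proof}

\section{Choosing the Rounding Functions}\label{sec:choose}
As in~\cite{CMSY15}, the local conditions show what the functions should look like. We first record what they exclude.

\begin{lemma}
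Let $(\fp,\fm)$ be $\alpha$-admissible. Then $\fp\ne\fm$ and $\alpha\ge2$. If $\fp$ is affine, then $\alpha\ge3$.
\end{lemma}
\begin{proof}
Condition (C1), with (C2) at $x=0$, gives $\fp(1)=0<\fm(1)$. Since $\varphi(1/2)=0$, we have $\fp(1/2)=\fm(1/2)\ge1$. Then (C2) at $x=1/2$ gives $\alpha\ge2$. If $\fp$ is affine, its values at $1/2$ and $1$ force $\fp(1-x)\ge2x$. Now (C2) gives $1+2(1-x)\le\alpha$ for all $x>0$, and we let $x\to0$.
\end{proof}

We therefore aim for $\alpha=2$ and take the smallest permitted $\fm$, the constant $1$. This confines $\fp$ between two curves.

\begin{lemma}
If $(\fp,1)$ is $2$-admissible, then $0\le\fp\le2$, and for $0<x<1$,
\[
2-\frac{x}{1-x}\ \le\ \fp(x)\ \le\ \frac{1-x}{x}.
\]
\end{lemma}
\begin{proof}
The right inequality is (C2) at $1-x$. Condition (C3) says that $\fp(x)=2-\fp(1-x)$. This turns the right inequality into the left one, and turns $\fp\ge0$ into $\fp\le2$.
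\end{proof}

The upper curve is convex and the lower curve is concave. They touch at $x=1/2$, where their common tangent is $3-4x$. Our $\fp$ is this tangent, truncated to the range $[0,2]$.

\section{Lower Bounds}\label{sec:lower}
Both lower bounds use the same instances. Given a $k$-layered graph $G$, let $\prec$ be the transitive closure of its edges. Fix a reference ranking that lists the layers in the opposite order $V_k,\dots,V_1$, with any order inside each layer. Set $c_{uv}=1$ if $v$ comes before $u$ in the reference ranking, and $c_{uv}=0$ otherwise. This is an unweighted transitive tournament. Let $W=\binom k2N^2$ be the number of pairs that span two layers.

\begin{lemma}\label{lem:cost}
Let $\delta\le1/2$.
\begin{enumerate}
\item[(a)] If $G$ is $\delta$-connected, then $\OPT\ge(1-\delta)^2\,W$.
\item[(b)] If $G$ is $(Q,\delta)$-sliceable, then $\OPT\le\bigl(\frac12+\frac1{2Q}+\delta+\frac1{k-1}\bigr)W$.
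\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take a feasible ranking, and let $\tau_\ell$ be the position of the $\lceil\delta N\rceil$-th vertex of $V_\ell$ in it. A vertex of $V_\ell$ placed after $\tau_{\ell+1}$ has no edge to the first $\lceil\delta N\rceil$ vertices of $V_{\ell+1}$. So there are fewer than $\delta N$ such vertices, and more than $(1-\delta)N\ge\delta N$ vertices of $V_\ell$ come before $\tau_{\ell+1}$. In particular, $\tau_\ell<\tau_{\ell+1}$.

Now let $\ell<\ell'$. More than $(1-\delta)N$ vertices of $V_\ell$ come before $\tau_{\ell'}$, and more than $(1-\delta)N$ vertices of $V_{\ell'}$ come at or after it. Each pair formed from these two groups costs $1$.

(b) Sort the vertices by $h$, breaking ties in favor of lower layers. This ranking is feasible. Pairs inside layers cost at most $kN^2/2=W/(k-1)$ in total. For $\ell<\ell'$, a pair $u\in V_\ell$, $v\in V_{\ell'}$ costs nothing if $h(v)<h(u)$. The number of such pairs is at least
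\[
\binom Q2\frac{(1-\delta)^2N^2}{Q^2}\ \ge\ \Bigl(\frac12-\frac1{2Q}-\delta\Bigr)N^2.\qedhere
\]
\end{proof}

\subsection{Integrality Gap of the Standard LP}
\begin{theorem}\label{thm:gap}
For every $\varepsilon>0$, some instance has $\OPT\ge(2-\varepsilon)\min_{x\in P}c\cdot x$ and $\OPT>0$.
\end{theorem}
\begin{proof}
Fix $k$ and $\delta$. Join consecutive layers by a $d$-regular bipartite graph whose second singular value is less than $\delta d$. Such graphs exist for a constant $d$ and arbitrarily large $N$~\cite{LPS88}. By the expander mixing lemma, $G$ is $\delta$-connected, so $\OPT\ge(1-\delta)^2W$.

Give comparable pairs their forced LP values, and set $x_{uv}=1/2$ on all other pairs. Constraint~(\ref{eq:tri}) clearly holds unless $x_{uv}=0$ or $x_{vw}=0$. If $x_{uv}=0$, then $v\prec u$, and transitivity gives $x_{uw}\le x_{vw}$. The other case is symmetric. Thus $x\in P$. Only $O(N)$ pairs are comparable, so $c\cdot x\le k^2N^2/4+O(N)$. As $N$ grows, the ratio of our two bounds tends to $2(1-\delta)^2(1-1/k)$.
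\end{proof}

\subsection{Lower Bound of $2$ for Constrained Ranking}
\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Choose $k$ and $Q$ large and $\delta$ small, so that the two bounds of Lemma~\ref{lem:cost} have ratio greater than $2-\varepsilon$. A $(2-\varepsilon)$-approximation then distinguishes the two cases of Theorem~\ref{thm:layers}.
\end{proof}

\subsection{From Two Layers to $k$ Layers}\label{sec:layers}
SSEH asserts that for every $\zeta>0$ there is a $\beta>0$ for which the following is NP-hard. Given a regular graph, distinguish whether some set containing a $\beta$ fraction of the vertices has edge expansion at most $\zeta$, or all such sets have edge expansion at least $1-\zeta$. We use it only through Manurangsi's theorem on balanced bicliques, stated here for the bipartite complement.

\begin{theorem}[Manurangsi~\cite{Man18}]\label{thm:biclique}
Assume SSEH. For every $\eta>0$, given a bipartite graph $H$ with sides $A$ and $B$ of size $m$, it is NP-hard to distinguish the following cases.
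\begin{itemize}
\item \textsc{Yes}: some $A'\subseteq A$ and $B'\subseteq B$, each of size at least $(1/2-\eta)m$, have no edge between them.
\item \textsc{No}: any $A'\subseteq A$ and $B'\subseteq B$, each of size at least $\eta m$, have an edge between them.
\end{itemize}
\end{theorem}

Bansal and Khot~\cite{BK09} derive the same conclusion from their conjecture.

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
Choose the constants
\[
r=\Bigl\lceil\frac{8k}{\delta^2}\Bigr\rceil,\qquad
M=\Bigl\lceil\frac{4Q(kr+1)}{\delta}\Bigr\rceil^2,\qquad
\eta=\frac{\delta}{4QM}.
\]
Let $H$ be an instance of Theorem~\ref{thm:biclique}, with $A=\{a_1,\dots,a_m\}$ and $B=\{b_1,\dots,b_m\}$. We may assume $m\ge1/\eta$, since smaller instances have constant size.

\medskip\noindent\textbf{Construction.}
Let $\Omega=A\cup B$. Write $\omega\le\omega'$ if $\omega=\omega'$, or if $\omega\in A$ and $\omega'\in B$ are adjacent in $H$. This is a partial order. A set $D\subseteq\Omega$ is a \emph{down-set} if it contains everything below each of its elements. Equivalently, $H$ has no edge between $A\setminus D$ and $B\cap D$. For strings $X,Y\in\Omega^M$, let
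\[
d(X,Y)=\bigl|\{i: X_i\not\le Y_i\}\bigr| .
\]
For $\theta\in[0,1]$, the symbols $\Pr_\theta$, $\Exp_\theta$ and $\Var_\theta$ refer to a random string with independent coordinates. Each coordinate is uniform in $B$ with probability $\theta$, and uniform in $A$ otherwise.

Each layer $V_\ell$ is a copy of $(\{1,\dots,m\}\times\{1,\dots,k\})^M$. To its vertex $((j_i,t_i))_{i\le M}$ we attach the string $X$ with $X_i=b_{j_i}$ if $t_i\le\ell$, and $X_i=a_{j_i}$ otherwise. The string of a uniformly random vertex of $V_\ell$ is then distributed according to $\Pr_{\ell/k}$. We join a vertex of $V_\ell$ with string $X$ to a vertex of $V_{\ell+1}$ with string $Y$ exactly when $d(X,Y)<r$. The resulting graph $G$ has layers of size $N=(mk)^M$ and can be built in polynomial time.

\medskip\noindent\textbf{The Yes case.}
Shrink $A'$ and $B'$ to size exactly $\lceil(1/2-\eta)m\rceil$. The set $D=(A\setminus A')\cup B'$ is a down-set, and its density in each of $A$ and $B$ is within $\eta$ of $1/2$. Let $s(X)$ be the number of coordinates of $X$ outside $D$. If $X_i\notin D$ and $X_i\le Y_i$, then $Y_i\notin D$. Hence $s(X)\le s(Y)+d(X,Y)$. Give a vertex of $V_\ell$ with string $X$ the \emph{score} $s(X)+\ell r$. Scores do not decrease along the edges of $G$.

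Let $Z$ be binomial with parameters $M$ and $1/2$. Every value of $Z$ has probability at most $1/\sqrt M$. Coupling coordinate by coordinate shows that, in any layer, the law of $s(X)$ is within total variation distance $\eta M$ of that of $Z$. For $1\le j<Q$, let $z_j$ be the least integer with $\Pr[Z\le z_j]\ge j/Q$. Since $\ell r\le kr$, the fraction of $V_\ell$ with score at most $z_j$ differs from $j/Q$ by at most
\[
\eta M+\frac{kr+1}{\sqrt M}\ \le\ \frac{\delta}{2Q}.
\]
Put $z_0=-\infty$ and $z_Q=\infty$, and let $h(v)=j$ when the score of $v$ lies in $(z_{j-1},z_j]$. Then $h$ does not decrease along edges, and it takes each value on at least a $(1-\delta)/Q$ fraction of each layer. So $G$ is $(Q,\delta)$-sliceable.

\medskip\noindent\textbf{The No case.}
Call a function $g:\Omega^M\to\mathbb Z$ \emph{tame} if it has two properties: changing one coordinate changes $g$ by at most $1$, and $g(X)\ge g(X')$ whenever $X_i\le X'_i$ for all $i$. Lemma~\ref{lem:var} below shows that every tame $g$ satisfies
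\begin{equation}\label{eq:var}
\Var_\theta[g]\ \le\ -\frac{d}{d\theta}\Exp_\theta[g]+2\eta M\qquad\text{for all }\theta\in[0,1].
\end{equation}
Note that $2\eta M\le\delta/2$.

Suppose that $S\subseteq V_\ell$ and $T\subseteq V_{\ell+1}$ have size at least $\delta N$ and are not joined by an edge. Define
\[
g(X)=\max\bigl(0,\ r-\min_Y d(X,Y)\bigr),
\]
where $Y$ ranges over the strings of the vertices in $T$. Changing one coordinate of $X$ changes each $d(X,Y)$ by at most $1$. By transitivity, lowering a coordinate of $X$ cannot increase $d(X,Y)$. So $g$ is tame. It takes values in $[0,r]$, equals $0$ on the strings of $S$, and equals $r$ on the strings of $T$. Thus
\[
\Pr\nolimits_{\ell/k}[g=0]\ge\delta,\qquad \Pr\nolimits_{(\ell+1)/k}[g=r]\ge\delta .
\]

Let $I=[\ell/k,(\ell+1)/k]$. The indicator functions of $\{g\ge1\}$ and $\{g\ge r\}$ are also tame. By~(\ref{eq:var}), their expectations have derivative at most $\delta/2$. Consequently, for every $\theta\in I$,
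\[
\Pr\nolimits_\theta[g=0]\ge\delta/2,\qquad \Pr\nolimits_\theta[g=r]\ge\delta/2 .
\]
Taking independent strings $X$ and $X'$, we obtain for every $\theta\in I$
\[
\Var_\theta[g]=\tfrac12\,\Exp_\theta\bigl[(g(X)-g(X'))^2\bigr]\ \ge\ \frac{r^2\delta^2}{4}\ \ge\ 2kr .
\]
Now integrate~(\ref{eq:var}) over $I$, which has length $1/k$. The left side gives at least $2r$. The right side gives at most $r+\delta/2$, because $0\le g\le r$. This is a contradiction, so $G$ is $\delta$-connected.
\end{proof}

We still have to establish the variance inequality.

\begin{lemma}\label{lem:var}
In the \textsc{No} case, every tame function satisfies~(\ref{eq:var}).
\end{lemma}
\begin{proof}
Fix an index $i$ and all coordinates other than $X_i$. As a function of $X_i$, the function $g$ takes integer values that differ pairwise by at most $1$. So it is a constant plus the indicator of a set $D\subseteq\Omega$, and $D$ is a down-set by monotonicity. Let $p_i=|D\cap A|/m$ and $q_i=|D\cap B|/m$; both depend on the other coordinates. The conditional variance of $g$ is $\mu_i(1-\mu_i)$, where $\mu_i=(1-\theta)p_i+\theta q_i$.

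There is no edge between $A\setminus D$ and $B\cap D$, so $q_i<\eta$ or $1-p_i<\eta$. In the first case,
\[
\mu_i\le p_i+q_i\le p_i-q_i+2\eta .
\]
In the second case,
\[
1-\mu_i\le(1-p_i)+(1-q_i)\le p_i-q_i+2\eta .
\]
Either way, $\mu_i(1-\mu_i)\le p_i-q_i+2\eta$.

The Efron--Stein inequality~\cite[Theorem 3.1]{BLM13} bounds the variance of a function of independent variables by the sum, over $i$, of its expected conditional variance given all variables but the $i$-th. Hence
\[
\Var_\theta[g]\le\sum_{i=1}^M\Exp_\theta[p_i-q_i]+2\eta M .
\]
Finally, differentiating the product measure one factor at a time gives $\frac{d}{d\theta}\Exp_\theta[g]=\sum_i\Exp_\theta[q_i-p_i]$.
\end{proof}

\section{Analysis of the Pivot Algorithm}\label{sec:pivot}
The pivot algorithm follows the recursive scheme of~\cite{ACN08,ZHJW07}. It rounds LP values at the two thresholds $1/4$ and $3/4$ instead of at $1/2$.

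\begin{proof}[Proof of Theorem~\ref{thm:pivot}]
Let $\alpha=8/3$ and $F(y)=\min(\alpha y-1,\ \alpha(1-y))$. If we place $u$ before $v$, the surplus of the pair is $\alpha(c_{uv}x_{uv}+c_{vu}x_{vu})-c_{uv}$. This is affine in $c_{uv}\in[0,1]$, and hence at least $F(x_{uv})$. It therefore suffices to find a feasible ranking $\pi$ with $\sum_{u\ne v}\pi_{uv}F(x_{uv})\ge0$. We will use the inequality
\begin{equation}\label{eq:F}
F(y)+F(z)\ge0\qquad\text{for }y,z\in[1/4,3/4]\text{ with }y+z\ge3/4 .
\end{equation}
If both minima are attained by the first expression, the sum is $\alpha(y+z)-2\ge0$. Otherwise one term is at least $2/3$ and the other is at least $-1/3$.

Write $u\to v$, and call this an \emph{arc}, if $x_{uv}>3/4$. Every arc has $F(x_{uv})\ge0$, and every constraint $u\prec v$ is an arc. We rank a set $U\subseteq V$ recursively. If $U$ contains no arc, all its rankings are feasible. Take any of them; by~(\ref{eq:F}), it or its reverse has a nonnegative sum of $F$-values.

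Otherwise, for each pivot $p\in U$, let $L_p=\{u\in U:u\to p\}$ and $R_p=\{v\in U:p\to v\}$. Consider the ordered splits $(L_p,U\setminus L_p)$ and $(U\setminus R_p,R_p)$. By~(\ref{eq:dom}), $L_p$ is closed under $\prec$-predecessors in $U$ and $R_p$ under $\prec$-successors, so both splits respect $\prec$. The \emph{gain} of a split $(L,R)$ is $\sum_{u\in L,v\in R}F(x_{uv})$.

We show below that the gains of all $2|U|$ splits have a nonnegative sum. A split with an empty side has gain $0$. Since $U$ contains an arc, some split has two nonempty sides, and so one such split has nonnegative gain. The algorithm picks it, ranks both sides recursively, and concatenates the results. The theorem then follows by induction.

In the sum of the gains, every term that involves the pivot comes from an arc and is nonnegative. We group the other terms by the triple formed by the pivot and the separated pair. A triple with no arc contributes nothing, and~(\ref{eq:tri}) excludes a cycle of three arcs. Three cases are left.

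\medskip\noindent\textbf{One arc $u\to v$, with third vertex $w$.}
Pivot $v$ contributes $F(x_{uw})$, and pivot $u$ contributes $F(x_{wv})$. Both arguments lie in $[1/4,3/4]$, and $x_{uw}+x_{wv}\ge x_{uv}>3/4$. So~(\ref{eq:F}) applies.

\medskip\noindent\textbf{Two arcs with a common head or tail, or three arcs.}
Here a pivot separates the other two vertices only when they form an arc, and it places them in the direction of that arc. All terms are nonnegative.

\medskip\noindent\textbf{Exactly two arcs, forming a path $u\to v\to w$.}
Pivot $v$ contributes $2F(x_{uw})$, pivot $w$ contributes $F(x_{vu})=\alpha x_{vu}-1$, and pivot $u$ contributes $F(x_{wv})=\alpha x_{wv}-1$. Let $y=x_{wu}$. Since $u\to w$ is not an arc, we have $1/4\le y\le x_{wv}+x_{vu}<1/2$. The total is at least
\[
\alpha y-2+2F(1-y)=\min\Bigl(\frac43-\frac83y,\ 8y-2\Bigr)\ge0.\qedhere
\]
\end{proof}

\end{document}
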